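\documentclass[11pt]{article}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\conbod}{\mathcal{K}^n}
\newcommand{\vol}{\text{\rm Vol}}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bk}{\mathbf{k}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Covariograms and the extremal bodies in Godbersen's inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Godbersen conjectured in 1938 that $V(K[k],-K[n-k])\le\binom nk\vol_n(K)$ for every convex body $K$ in $\R^n$, and that for $0<k<n$ only simplices give equality. Kotrbat\'y and Mouamine recently proved the inequality and identified the extremizers among polytopes. In this paper, we determine the extremizers among all convex bodies, which completes the conjecture. We also prove its higher-order version, again with all cases of equality. The proof expands an integrated covariogram and leads to a characterization of simplices by the way their support sets intersect.
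\end{abstract}

\section{Introduction}\label{s:intro}
Let $\R^n$ be equipped with the standard inner product $\langle\cdot,\cdot\rangle$, and let $\vol_m$ stand for $m$-dimensional Lebesgue measure. The symbol $\conbod$ denotes the class of convex bodies in $\R^n$, that is, of compact convex sets with interior points. For a compact convex set $L$ and $u\ne0$, we put $h_L(u)=\max_{x\in L}\langle x,u\rangle$, and we call $F(L,u)=\{x\in L:\langle x,u\rangle=h_L(u)\}$ a \textbf{support set} of $L$. A facet of $L$ is a face of dimension $\dim L-1$. In a mixed volume, $L[m]$ indicates that $L$ is repeated $m$ times. Our general reference is \cite{Sch}, and the facts we need are gathered in Section~\ref{s:prelim}.

The \textbf{difference body} of $K\in\conbod$ is $DK=K+(-K)$. Rogers and Shephard \cite{RS57} proved that
\begin{equation}\label{e:RS}
\vol_n(DK)=\sum_{k=0}^n\binom nk V(K[k],-K[n-k])\le\binom{2n}{n}\vol_n(K),
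\end{equation}
with equality only for simplices. \textbf{Godbersen's conjecture} \cite{God} says that this is true term by term:
\begin{equation}\label{e:God}
V(K[k],-K[n-k])\le\binom nk\vol_n(K),\qquad 0<k<n,
\end{equation}
with equality if, and only if, $K$ is a simplex. The cases $k=1$ and $k=n-1$ are classical. Weaker general bounds were obtained in \cite{AEFO}, and the conjecture was verified for anti-blocking and locally anti-blocking bodies in \cite{ASS,Sad}.

In 2026, Kotrbat\'y and Mouamine \cite{KM} proved \eqref{e:God}, and showed that simplices are the only extremal \emph{polytopes}. To our knowledge, the case of equality for general convex bodies has remained open for $2\le k\le n-2$. It cannot be reached by approximation. Nor does it follow from a general theorem, since equality in the monotonicity of mixed volumes is a difficult problem in its own right; see \cite[Section 7.6]{Sch} and \cite{vHW}.

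Both \eqref{e:RS} and \eqref{e:God} have versions of higher order, which arise from the following function.

\begin{definition}
For $K\in\conbod$ and $p\ge1$, the \textbf{covariogram of order $p$} of $K$ is
$$g_K(x_1,\dots,x_p)=\vol_n\big(K\cap(K+x_1)\cap\dots\cap(K+x_p)\big).$$
Its support is denoted by $D_pK\subset\R^{np}$.
\end{definition}

Schneider \cite{Sch70} showed that $\vol_{np}(D_pK)\le\binom{np+n}{n}\vol_n(K)^p$. Write $\Delta_pK=\{(x,\dots,x):x\in K\}\subset\R^{np}$, and let $\iota_jK$ be the copy of $K$ in the $j$th factor of $\R^{np}$. The volume of $D_pK$ is a positive combination of the mixed volumes
$$V_{\bk}(K)=V\big(-\Delta_pK[n-k_0],\iota_1K[n-k_1],\dots,\iota_pK[n-k_p]\big),$$
where $\bk=(k_0,\dots,k_p)$ has non-negative integer entries with sum $|\bk|=n$. The \textbf{higher-order Godbersen conjecture} states that
\begin{equation}\label{e:main}
V_{\bk}(K)\le\frac{(n!)^{p+1}}{(np)!\,k_0!\cdots k_p!}\vol_n(K)^p ,
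\end{equation}
with equality only for simplices as soon as two entries of $\bk$ are non-zero. For $p=1$ this is Godbersen's conjecture. Kotrbat\'y \cite{Kot} proposed \eqref{e:main} and proved it for anti-blocking bodies. Fry\v{s} and Kotrbat\'y \cite{FK} recently verified several of its consequences. Related questions on mixed functionals appear in earlier work of Schneider \cite{Sch00}.

The goal of this paper is to prove this conjecture in full, for every $p\ge1$ and every convex body (Theorem~\ref{t:main}). Parts of our argument resemble the treatment of Zhang's inequality by Langharst, Roysdon and Zvavitch \cite{LRZ}, which builds on \cite{Cha,GZ}. There, the intersections defining the covariogram are measured by something other than volume, and the resulting function is integrated by Fubini's theorem. It is then compared with a cone determined by its behaviour at the origin, and equality forces it to be conical. We measure the intersections by mixed volumes, in the spirit of \cite{AB}, and we follow the behaviour at the origin to all orders instead of the first.

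In Section~\ref{s:ineq}, we introduce this covariogram and prove \eqref{e:main}. The proof compares the diagonal copy of $K$ with the product $K^{p+1}$. We understand this comparison to be the one behind the theorem of \cite{KM}, and we claim no credit for it; its extension to $p\ge2$ is short. The main contribution of the paper is the case of equality, which occupies Sections~\ref{s:equal}--\ref{s:simplex}.

In Section~\ref{s:equal}, we show that equality in \eqref{e:main} implies
$$F(K,u_0)\cap\dots\cap F(K,u_p)\ne\emptyset$$
whenever each $u_j$ is a $(k_j-1)$-extreme normal vector of $K$ (indices with $k_j=0$ are omitted). Section~\ref{s:lem} contains lemmas on such support sets. In Section~\ref{s:simplex}, we prove the following characterization: if $a,b\ge1$ and $a+b=n$, and every support set with an $(a-1)$-extreme normal meets every support set with a $(b-1)$-extreme normal, then $K$ is a simplex. The difficulty is that $K$ is not known to have a single facet. We produce one by two applications of a cone comparison.

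We close in Section~\ref{s:app} with applications to unbalanced difference bodies and to stability.

\section{Preliminaries}\label{s:prelim}
For non-empty compact convex sets $L_1,\dots,L_q\subset\R^N$ and $t_i\ge0$, one has
\begin{equation}\label{e:mink}
\vol_N\Big(\sum_it_iL_i\Big)=\sum_{m_1+\dots+m_q=N}\frac{N!}{m_1!\cdots m_q!}V(L_1[m_1],\dots,L_q[m_q])\,t_1^{m_1}\cdots t_q^{m_q}.
\end{equation}
Mixed volumes are non-negative, continuous, Minkowski linear and increasing in each argument. They vanish if a set is repeated more often than its dimension. If $K\in\conbod$, $G$ is a $b$-dimensional compact convex set, and $\bar K$ is the orthogonal projection of $K$ along $\aff G$, then \cite[Theorem 5.3.1]{Sch}
\begin{equation}\label{e:proj}
V(K[n-b],G[b])=\binom nb^{-1}\vol_b(G)\vol_{n-b}(\bar K).
\end{equation}

Let $A$ be a closed convex set in a finite-dimensional space, and let $x\in A$. The set
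$$\dir_A(x)=\{y:x\pm\varepsilon y\in A\text{ for some }\varepsilon>0\}$$
is the linear space parallel to the smallest face of $A$ containing $x$. We denote its dimension by $d_A(x)$. Since $\dir_{A\cap A'}(x)=\dir_A(x)\cap\dir_{A'}(x)$, every affine subspace $W\ni x$ satisfies (cf.\ \cite{Dub})
\begin{equation}\label{e:dubins}
d_A(x)\le d_{A\cap W}(x)+\operatorname{codim}W .
\end{equation}

It will be convenient to describe support sets by affine functions.

\begin{definition}
Let $L$ be a compact convex set of dimension $m\ge1$. We denote by $C(L)$ the cone of affine functions on $\aff L$ that are non-negative on $L$. For $f\in C(L)$ and $j\ge0$, we set
$$Z(f)=\{x\in L:f(x)=0\},\qquad \Sigma_j(L)=\{f\in C(L):d_{C(L)}(f)\le j\}.$$
\end{definition}

The cone $C(L)$ is closed and pointed, and has dimension $m+1$. If $o$ is a relative interior point of $L$, then $\{f\in C(L):f(o)=1\}$ is a compact base of it. The interior of $C(L)$ consists of the functions with $Z(f)=\emptyset$, so $Z(f)\neq\emptyset$ whenever $f\in\Sigma_m(L)$. Moreover, $\Sigma_0(L)=\{0\}$, and $\Sigma_1(L)$ is the union of the extreme rays of $C(L)$.

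For $K\in\conbod$, the non-zero boundary points of $C(K)$ are the functions $f_u=h_K(u)-\langle u,\cdot\rangle$ with $u\neq0$, and $Z(f_u)=F(K,u)$. The number $d_{C(K)}(f_u)$ is the dimension of the touching cone of $K$ at $u$. Thus, $f_u\in\Sigma_j(K)$ means precisely that $u$ is a $(j-1)$-extreme normal vector in the sense of \cite[Section 2.2]{Sch}.

\begin{definition}
Let $K\in\conbod$ and $1\le j\le n$. A compact convex set $L\subset K$ is a \textbf{$j$-transversal} of $K$ if it meets $Z(f)$ for every $f\in\Sigma_j(K)$.
\end{definition}

We shall use two classical results. The first is Favard's characterization of tangential bodies \cite[Theorem 7.6.17]{Sch}.

\begin{proposition}[Favard]\label{p:favard}
Let $K\in\conbod$, let $L\subset K$ be non-empty, compact and convex, and let $1\le j\le n$. Then $V(K[n-j],L[j])=\vol_n(K)$ if, and only if, $L$ is a $j$-transversal of $K$.
\end{proposition}

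In \cite{Sch}, the set $L$ is assumed to have interior points. The general case follows by applying the result to the set of points of $K$ within distance $\varepsilon$ of $L$, and letting $\varepsilon\to0$. Note that a $j$-transversal has dimension at least $j$, since the mixed volume is positive.

\begin{proposition}[Larman and Rogers \cite{LR}]\label{p:LR}
Any two exposed points of a finite-dimensional compact convex set $Q$ are joined by a continuous path in the one-skeleton $\{x\in Q:d_Q(x)\le1\}$.
\end{proposition}

\section{Generalizations of Godbersen's Inequality}\label{s:ineq}
Fix $K\in\conbod$. For $t=(t_0,\dots,t_p)$ with $t_j\geq0$, and $x=(x_1,\dots,x_p)\in\R^{np}$, we put
$$K(t,x)=t_0K\cap(t_1K+x_1)\cap\dots\cap(t_pK+x_p).$$
This set is non-empty exactly when $x$ belongs to
$$D(t)=t_0\Delta_pK+t_1\iota_1(-K)+\dots+t_p\iota_p(-K).$$
In particular, $D(1,\dots,1)=D_pK$.

\begin{definition}
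For a compact convex set $F\subset K$ and $r\ge0$, the \textbf{mixed covariogram} of $K$ with respect to $F$ is
$$g_{K,F}(r,t,x)=\vol_n\big(rF+K(t,x)\big),$$
where a sum with an empty summand is empty.
\end{definition}

Let $N=n(p+1)$, and let $K_0,\dots,K_p$ be the copies of $K$ in the $p+1$ factors of $\R^N$. The map $(y_0,\dots,y_p)\mapsto(y_0,y_0-y_1,\dots,y_0-y_p)$ preserves volume. It sends $r\Delta_{p+1}F+\sum_jt_jK_j$ to the set whose section over $x$ is $rF+K(t,x)$. Fubini's theorem therefore gives
\begin{equation}\label{e:fubini}
\int_{\R^{np}}g_{K,F}(r,t,x)\,dx=\vol_N\Big(r\Delta_{p+1}F+\sum_{j=0}^pt_jK_j\Big).
\end{equation}

The right-hand side is a polynomial, and it also makes sense for $p=0$. For $p\ge0$ and $\bi\in\{0,\dots,n\}^{p+1}$, we define numbers $w_{\bi}(F)$ by
\begin{equation}\label{e:w}
\vol_N\Big(r\Delta_{p+1}F+\sum_{j=0}^pt_jK_j\Big)=\vol_n(K)^{p+1}\sum_{\bi}w_{\bi}(F)\,r^{|\bi|}\prod_{j=0}^p\binom{n}{i_j}t_j^{\,n-i_j}.
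\end{equation}
Thus $w_{\bi}(\emptyset)=0$. For $F\ne\emptyset$, one has $w_{\mathbf 0}(F)=1$, and \eqref{e:mink} yields
\begin{equation}\label{e:wV}
w_{\bi}(F)=\frac{N!\,i_0!\cdots i_p!}{|\bi|!\,(n!)^{p+1}\vol_n(K)^{p+1}}\,V\big(\Delta_{p+1}F[|\bi|],K_0[n-i_0],\dots,K_p[n-i_p]\big).
\end{equation}
When $p=0$, this reads $w_i(F)=V(K[n-i],F[i])/\vol_n(K)$.

\begin{lemma}\label{l:mono}
The numbers $w_{\bi}(F)$ lie in $[0,1]$ and are increasing in $F$. If $w_{\bk}(F)=1$, then $w_{\bi}(F)=1$ for every $\bi$ with $i_j\le k_j$ for all $j$.
\end{lemma}
\begin{proof}
Non-negativity and monotonicity follow from \eqref{e:wV}. Let $F\neq\emptyset$ and $\bi\ne\mathbf 0$. In \eqref{e:wV}, replace one copy of $\Delta_{p+1}F$ by the larger set $K_0+\dots+K_p$, and expand. The terms with $i_j=0$ vanish, because the $n$-dimensional set $K_j$ then occurs $n+1$ times. With $e_j$ denoting the $j$th coordinate vector, we obtain
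$$w_{\bi}(F)\le\sum_{j:\,i_j\ge1}\frac{i_j}{|\bi|}\,w_{\bi-e_j}(F).$$
The right-hand side is a convex combination with positive weights. Both remaining claims follow by induction.
\end{proof}

\begin{theorem}[Godbersen's Inequality of Order $p$]\label{t:ineq}
For $K\in\conbod$, $p\ge1$ and $|\bk|=n$, one has
\begin{equation}\label{e:Vw}
V_{\bk}(K)=w_{\bk}(K)\,\frac{(n!)^{p+1}}{(np)!\,k_0!\cdots k_p!}\vol_n(K)^p .
\end{equation}
Consequently, \eqref{e:main} holds. There is equality if $K$ is a simplex.
\end{theorem}
\begin{proof}
Take $F=K$ in \eqref{e:fubini}. As $r\to\infty$, the function $r^{-n}g_{K,K}(r,t,\cdot)$ converges boundedly to $\vol_n(K)$ on $D(t)$, and it vanishes elsewhere. Also, $w_{\bi}(K)=0$ for $|\bi|>n$, since $\dim\Delta_{p+1}K=n$. Hence,
\begin{equation}\label{e:top}
\vol_{np}(D(t))=\vol_n(K)^p\sum_{|\bk|=n}w_{\bk}(K)\prod_{j=0}^p\binom{n}{k_j}t_j^{\,n-k_j}.
\end{equation}
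Expanding $\vol_{np}(-D(t))$ by \eqref{e:mink} and comparing coefficients gives \eqref{e:Vw}. Then \eqref{e:main} follows from Lemma~\ref{l:mono}.

Now let $K$ be a simplex, and let $\ell_0,\dots,\ell_n$ be the linear parts of its barycentric coordinates. Put
$$\sigma(x)=\sum_{i=0}^n\max\{0,\ell_i(x_1),\dots,\ell_i(x_p)\}.$$
The set $K\cap\bigcap_j(K+x_j)$ is a translate of $(1-\sigma(x))K$ when $\sigma(x)\le1$, and is empty otherwise. As $\sigma$ is positively homogeneous,
$$\vol_n(K)^{p+1}=\int_{\R^{np}}g_K=\vol_n(K)\vol_{np}(D_pK)\,np\int_0^1(1-s)^ns^{np-1}ds=\frac{\vol_n(K)\vol_{np}(D_pK)}{\binom{np+n}{n}} .$$
Since $\sum_{|\bk|=n}\prod_j\binom{n}{k_j}=\binom{np+n}{n}$, formula \eqref{e:top} forces $w_{\bk}(K)=1$ whenever $|\bk|=n$.
\end{proof}

\section{Equality and the Intersection of Support Sets}\label{s:equal}
We now isolate one factor of the product in \eqref{e:w}. For $s\in[0,1]$ and $x\in K$, let
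$$M_s(x)=\{z\in K:x\in sz+(1-s)K\}.$$
For $s>0$, this is the intersection of $K$ with a homothetic copy of $-K$, and $M_0(x)=K$. We write $B_i(s)=\binom nis^i(1-s)^{n-i}$; these polynomials are linearly independent and sum to one.

\begin{lemma}\label{l:fubini}
Let $F\subset K$ be compact and convex, let $p\ge1$, and let $\bi'\in\{0,\dots,n\}^p$. For $s\in[0,1]$,
\begin{equation}\label{e:bern}
\sum_{i=0}^n\big(1-w_{(\bi',i)}(F)\big)B_i(s)=\frac1{\vol_n(K)}\int_K\big(1-w_{\bi'}(F\cap M_s(x))\big)\,dx .
\end{equation}
\end{lemma}
\begin{proof}
For $s_0,\dots,s_p\in(0,1]$, consider the compact set
$$E=\{(x_0,\dots,x_p)\in K^{p+1}:F\cap M_{s_0}(x_0)\cap\dots\cap M_{s_p}(x_p)\neq\emptyset\}.$$
It is the image of $\Delta_{p+1}F+\sum_j\frac{1-s_j}{s_j}K_j$ under the map $(y_j)\mapsto(s_jy_j)$. By \eqref{e:w},
$$\vol_N(E)=\vol_n(K)^{p+1}\sum_{\bi}w_{\bi}(F)\prod_{j=0}^pB_{i_j}(s_j).$$
By continuity of volume, this remains true if some $s_j$ vanish.

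The section of $E$ at $x_p=x$ is a set of the same kind, with one factor fewer and with $F\cap M_{s_p}(x)$ in place of $F$. We apply Fubini's theorem and compare the coefficients of $\prod_{j<p}B_{i_j}(s_j)$. The integrands are measurable, being linear combinations of volumes of such sections. Subtracting the resulting identity from $\sum_iB_i(s)=1$ gives \eqref{e:bern}.
\end{proof}

The integrand in \eqref{e:bern} is non-negative. We can therefore read geometric information from the order to which the left-hand side vanishes at $s=0$.

\begin{proposition}\label{p:helly}
Let $F\subset K$ be compact and convex, let $p\ge0$, and let $\bk\in\{0,\dots,n\}^{p+1}$. If $w_{\bk}(F)=1$, then
$$F\cap Z(f_0)\cap\dots\cap Z(f_p)\ne\emptyset\qquad\text{for all }f_j\in\Sigma_{k_j}(K).$$
\end{proposition}
\begin{proof}
We use induction on $p$. For $p=0$, the claim is trivial if $k_0=0$, and is Proposition~\ref{p:favard} otherwise.

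Let $p\ge1$, and write $\bk=(\bk',k)$. By Lemma~\ref{l:mono}, $w_{(\bk',i)}(F)=1$ for $i\le k$. Hence, \eqref{e:bern} gives
\begin{equation}\label{e:upper}
\frac1{\vol_n(K)}\int_K\big(1-w_{\bk'}(F\cap M_s(x))\big)\,dx\le\sum_{i>k}B_i(s)=O(s^{k+1})\qquad(s\to0^+).
\end{equation}
Taking $s=0$ shows that $w_{\bk'}(F)=1$. This settles the case $f_p=0$.

Suppose that $f_p\ne0$, so that $k\ge1$, and that the intersection in the statement is empty. By compactness, there is $\varepsilon\in(0,\max_Kf_p)$ such that $F'=F\cap\{f_p\le\varepsilon\}$ is disjoint from $\bigcap_{j<p}Z(f_j)$. The induction hypothesis gives $w_{\bk'}(F')<1$. The set $L=K\cap\{f_p\ge\varepsilon\}$ is disjoint from $Z(f_p)$, so $w_k(L)<1$ by Proposition~\ref{p:favard}.

If $x\in K\setminus(sL+(1-s)K)$, then $M_s(x)$ is disjoint from $L$, and thus $F\cap M_s(x)\subset F'$. The relative volume in $K$ of the set of such $x$ is
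$$\sum_{i=0}^n(1-w_i(L))B_i(s)\ge(1-w_k(L))B_k(s).$$
Therefore, the left-hand side of \eqref{e:upper} is at least $(1-w_{\bk'}(F'))(1-w_k(L))B_k(s)$. This is of exact order $s^k$, a contradiction.
\end{proof}

\section{Lemmas Concerning Extreme Support Sets}\label{s:lem}
The first lemma will reduce the case of $p+1$ support sets to that of two. For polytopes, a walk along edges of this kind is used for weight balancing in \cite{Barba}.

\begin{lemma}\label{l:merge}
For $K\in\conbod$ and $k,l\ge0$, one has $\overline{\Sigma_{k+l}(K)}\subset\overline{\Sigma_k(K)}+\overline{\Sigma_l(K)}$.
\end{lemma}
\begin{proof}
Write $C=C(K)$. The sum of two closed subsets of a pointed closed convex cone is closed. So it suffices to decompose a non-zero $f\in\Sigma_{k+l}(K)$.

The compact convex set $Q=C\cap(f-C)$ lies in the smallest face of $C$ containing $f$, which has dimension at most $k+l$. For $g\in Q$, the spaces $\dir_C(g)$ and $\dir_C(f-g)$ lie in the span of this face, and their intersection is $\dir_Q(g)$. Hence, if $d_Q(g)\le1$, then
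$$d_C(g)+d_C(f-g)\le k+l+1,$$
so that $g\in\Sigma_k(K)$ or $f-g\in\Sigma_l(K)$.

The points $0$ and $f$ are exposed in $Q$ by evaluation at an interior point of $K$. By Proposition~\ref{p:LR}, they are joined by a path covered by the closed sets $\overline{\Sigma_k(K)}$ and $f-\overline{\Sigma_l(K)}$. The first set contains $0$ and the second contains $f$. By connectedness, they have a common point.
\end{proof}

\begin{lemma}\label{l:stable}
Let $R$ be a compact convex set in a finite-dimensional normed space, and let $\Lambda$ be a linear map on that space. Put $R(\psi)=\{\chi\in R:\Lambda\chi=\Lambda\psi\}$. Suppose that $\varphi$ is an extreme point of $R(\varphi)$, and fix $\varepsilon>0$ and $q\ge1$. If $\psi\in R$ is close enough to $\varphi$, then every representation of $\psi$ as a convex combination of at most $q$ points of $R(\psi)$ uses a point within distance $\varepsilon$ of $\varphi$.
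\end{lemma}
\begin{proof}
Otherwise, there are $\psi_\nu\to\varphi$ with representations using only points at distance more than $\varepsilon$ from $\varphi$. Along a subsequence, the points and the weights converge. In the limit, $\varphi$ is a convex combination of points of $R(\varphi)\setminus\{\varphi\}$, which is impossible.
\end{proof}

We next show how extreme normals of a support set give rise to extreme normals of the body.

\begin{lemma}\label{l:lift}
Let $F$ be a support set of $K\in\conbod$, of dimension $m\ge1$. Let $\varphi\in\Sigma_j(F)\setminus\{0\}$, and let $U\subset\R^n$ be an open set containing $Z(\varphi)$. Then:
\begin{enumerate}
\item[(i)] there is $g\in\Sigma_j(K)$ with $Z(g)\cap F\subset U$;
\item[(ii)] there is $f\in\Sigma_{j+n-m}(K)$ with $Z(f)\subset U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $F=Z(f_0)$ with $f_0\in C(K)$. Fix a relative interior point $o$ of $F$, normalize $\varphi(o)=1$, and let $R=\{\psi\in C(F):\psi(o)=1\}$. Choose a linear map $\Lambda$ from the affine functions on $\aff F$ to $\R^j$ that is injective on $\dir_{C(F)}(\varphi)$ and whose first coordinate is $\psi\mapsto\psi(o)$. Then $\varphi$ is an extreme point of $R(\varphi)$.

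Choose $\varepsilon>0$ so that every $\psi$ with $\|\psi-\varphi\|\le\varepsilon$ is positive on the compact set $F\setminus U$. Then fix $\eta\in(0,1)$ so small that Lemma~\ref{l:stable}, with $q=n+2$, applies to
$$\varphi_\eta=(1-\eta)\varphi+\eta .$$
Let $\pi$ be the orthogonal projection onto $\aff F$. Since $\varphi_\eta>0$ on $F$, and $f_0>0$ on $K\setminus F$, we have $\varphi_\eta\circ\pi+\lambda f_0\in C(K)$ for all large $\lambda$.

(i) The set
$$S=\{g\in C(K):\Lambda(g|_{\aff F})=\Lambda\varphi_\eta\}$$
is closed and convex, and contains no line. Its extreme points lie in $\Sigma_j(K)$, by \eqref{e:dubins}. A recession direction of $S$ is an element of $C(K)$ vanishing at $o$, and so it vanishes on $F$.

By \cite[Theorem 18.5]{Roc} and Carath\'eodory's theorem, the point $\varphi_\eta\circ\pi+\lambda f_0$ of $S$ is a convex combination of at most $n+2$ extreme points, plus a recession direction. Restrict this representation to $\aff F$. Lemma~\ref{l:stable} yields an extreme point $g$ of $S$ whose restriction is within $\varepsilon$ of $\varphi$. Thus $g>0$ on $F\setminus U$.

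(ii) For large $\lambda$, the affine subspace
$$W_\lambda=\{\psi\circ\pi+\lambda f_0:\Lambda\psi=\Lambda\varphi_\eta\}$$
has codimension at most $j+n-m$ among the affine functions on $\R^n$. If $\psi\circ\pi+\lambda f_0\in C(K)\cap W_\lambda$, then $\psi\in R(\varphi_\eta)$. So $C(K)\cap W_\lambda$ is compact, and it contains $\varphi_\eta\circ\pi+\lambda f_0$. As in (i), it has an extreme point
$$f_\lambda=\psi_\lambda\circ\pi+\lambda f_0\in\Sigma_{j+n-m}(K)\qquad\text{with }\|\psi_\lambda-\varphi\|\le\varepsilon .$$

Suppose that there are points $x_\lambda\in Z(f_\lambda)\setminus U$ for a sequence $\lambda\to\infty$. The functions $\psi_\lambda\circ\pi$ are uniformly bounded on $K$, so $f_0(x_\lambda)\to0$. Along a subsequence, $x_\lambda\to x\in F\setminus U$ and $\psi_\lambda\to\psi$, where $\|\psi-\varphi\|\le\varepsilon$. But $\psi_\lambda(\pi x_\lambda)=-\lambda f_0(x_\lambda)\le0$, whence $\psi(x)\le0$. This contradicts the choice of $\varepsilon$. So $Z(f_\lambda)\subset U$ for large $\lambda$.
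\end{proof}

\section{A Characterization of the Simplex}\label{s:simplex}
\begin{definition}
Let $a,b\ge1$. A convex body $K$ has \textbf{property $(\mathrm P_{a,b})$} if $Z(f)\cap Z(g)\ne\emptyset$ for all $f\in\Sigma_a(K)$ and $g\in\Sigma_b(K)$.
\end{definition}

In other words, $Z(f)$ is a $b$-transversal for every $f\in\Sigma_a(K)$. Equivalently, $Z(g)$ is an $a$-transversal for every $g\in\Sigma_b(K)$. In particular,
\begin{equation}\label{e:dim}
\dim Z(f)\ge b\quad\text{for }f\in\Sigma_a(K),\qquad\dim Z(g)\ge a\quad\text{for }g\in\Sigma_b(K).
\end{equation}

We now take $a+b=n$, and study a $b$-transversal $G$ of the least possible dimension $b$. Choose coordinates $(x,y)\in\R^a\times\R^b$ in which $G\subset\{0\}\times\R^b$, and regard $G$ as a subset of $\R^b$. Let $\bar K\subset\R^a$ be the projection of $K$, and let $K^x=\{y:(x,y)\in K\}$. For $x\in\bar K$, put $\|x\|=\inf\{\lambda>0:x\in\lambda\bar K\}$. This function is convex, and it is less than $1$ on $\inte\bar K$.

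The next lemma is the cone comparison mentioned in the introduction. It is the case of equality in the inequality of Rogers and Shephard for sections and projections \cite{RS58}.

\begin{lemma}\label{l:cone}
Let $G$ be a $b$-dimensional $b$-transversal of $K\in\conbod$, where $1\le b\le n-1$. Then there is a map $z:\inte\bar K\to\R^b$, positively homogeneous of degree one, such that
$$K^x=(1-\|x\|)G+z(x)\qquad\text{for all }x\in\inte\bar K.$$
\end{lemma}
\begin{proof}
For $x\in\bar K\setminus\{0\}$, convexity gives
\begin{equation}\label{e:incl}
K^x\supset(1-\|x\|)G+\|x\|K^{x/\|x\|}.
\end{equation}
Using \eqref{e:proj}, we deduce that
$$\vol_n(K)\ge\vol_b(G)\int_{\bar K}(1-\|x\|)^bdx=\binom nb^{-1}\vol_b(G)\vol_a(\bar K)=V(K[a],G[b]).$$
By Proposition~\ref{p:favard}, there is equality. Hence $\vol_b(K^x)=(1-\|x\|)^b\vol_b(G)$ almost everywhere, and, by continuity, everywhere in $\inte\bar K$.

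For non-zero $x\in\inte\bar K$, it follows that $K^{x/\|x\|}$ is a single point and that \eqref{e:incl} is an equality. We let $z(x)$ be $\|x\|$ times this point. If $0\in\inte\bar K$, then $K^0=G$, and we put $z(0)=0$.
\end{proof}

\begin{lemma}\label{l:facet}
Let $K\in\conbod$ have property $(\mathrm P_{a,b})$, where $a+b=n$, and let $G$ be a $b$-dimensional $b$-transversal of $K$. Then:
\begin{enumerate}
\item[(i)] if $G$ has a facet, then $K$ has a facet;
\item[(ii)] there is $g\in\Sigma_b(K)$ such that $Z(g)$ is $a$-dimensional and has a facet.
\end{enumerate}
\end{lemma}
\begin{proof}
For $v\in\R^b$, the function $H_v(x)=h_{K^x}(v)$ is concave on $\bar K$. By Lemma~\ref{l:cone},
\begin{equation}\label{e:H}
H_v(x)=(1-\|x\|)h_G(v)+\langle z(x),v\rangle\qquad\text{on }\inte\bar K.
\end{equation}
Call $v\neq0$ \emph{regular} if $F(G,v)$ is a single point. Almost every $v$ is regular.

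Let $v$ be regular, and let $H_v$ be differentiable at $x_0\in\inte\bar K$, with tangent affine function $\tau$. Then
$$g(x,y)=\tau(x)-\langle v,y\rangle$$
belongs to $C(K)$, and it vanishes at a point $(x_0,y_0)\in K$. We claim that $g\in\Sigma_b(K)$.

The functions $\ell(x)-t\langle v,y\rangle$, with $\ell$ affine and $t\in\R$, form a linear space $W$ of codimension $b-1$. Suppose that $g=g_1+g_2$, where $g_i=\ell_i-t_i\langle v,\cdot\rangle\in C(K)\cap W$. Each $g_i$ vanishes at $(x_0,y_0)$. Since $y_0$ maximizes $\langle v,\cdot\rangle$ on the $b$-dimensional set $K^{x_0}$, we must have $t_i\ge0$. Then $\ell_i\ge t_iH_v$ on $\bar K$, with equality at $x_0$. Hence $\ell_i=t_i\tau$ and $g_i=t_ig$. So $g$ spans an extreme ray of $C(K)\cap W$, and the claim follows from \eqref{e:dubins}.

By \eqref{e:dim}, we have $\dim Z(g)\ge a$. Since $v$ is regular, $Z(g)$ has at most one point over each $x\in\inte\bar K$. Its relative interior lies over $\inte\bar K$, because it contains $(x_0,y_0)$. Therefore, $Z(g)$ is $a$-dimensional and projects injectively onto a convex body in $\R^a$. This body contains $x_0$, and $H_v$ is affine on it. As the points $x_0$ are dense, every non-empty open subset of $\bar K$ contains an open ball on which $H_v$ is affine.

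The function $h_G$ is not linear, so there are regular $v_0,\dots,v_b$ for which the vectors $(h_G(v_i),v_i)$ form a basis of $\R^{b+1}$. Shrinking $b+1$ times, we find an open ball $U_0\subset\inte\bar K\setminus\{0\}$ on which all the $H_{v_i}$ are affine. By \eqref{e:H}, both $\|\cdot\|$ and $z$ are affine on $U_0$. By homogeneity, there are $\alpha\in\R^a$ and a linear map $A$ such that
$$\|x\|=\langle\alpha,x\rangle,\quad z(x)=Ax\qquad\text{on }U=\{\lambda x:x\in U_0,\ 0<\lambda<1/\|x\|\}.$$

Now let $v\ne0$ be arbitrary. The concave function $H_v$ is affine on the open set $U$, and so
$$g_v(x,y)=(1-\langle\alpha,x\rangle)h_G(v)+\langle Ax-y,v\rangle$$
belongs to $C(K)\setminus\{0\}$. Over each $x\in U$, the set $Z(g_v)$ contains a homothetic copy of $F(G,v)$. Thus $\dim Z(g_v)\ge a+\dim F(G,v)$. If $F(G,v)$ is a facet of $G$, then $Z(g_v)$ is a facet of $K$. This proves (i).

For (ii), take $v$ regular. Then $g_v$ is the function $g$ considered above, for any $x_0\in U$. So $g_v\in\Sigma_b(K)$, and $Z(g_v)$ projects injectively onto a convex body $\bar G$ with $U\subset\bar G\subset\bar K$. By convexity of $\|\cdot\|$, we have $\langle\alpha,x\rangle\le\|x\|\le1$ on $\bar K$. On the other hand, $\langle\alpha,\cdot\rangle=1$ on the $(a-1)$-dimensional set $\{x/\|x\|:x\in U_0\}\subset\bar G$. Hence $\bar G$ has a facet, and so does $Z(g_v)$.
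\end{proof}

\begin{theorem}\label{t:simplex}
Let $a,b\ge1$ and $a+b=n$. If $K\in\conbod$ has property $(\mathrm P_{a,b})$, then $K$ is a simplex.
\end{theorem}
\begin{proof}
We use induction on $n\ge2$. By symmetry, we may assume that $b\le a$.

\medskip\noindent\emph{Step 1. Every support set $F$ of dimension $m>b$ is a simplex, and its $b$-dimensional faces are $b$-transversals of $K$.}

There is no such $F$ when $n=2$. In general, let $\varphi\in\Sigma_{m-b}(F)\setminus\{0\}$. Then $Z(\varphi)$ is a $b$-transversal of $K$. Indeed, suppose it were disjoint from $Z(g)$ for some $g\in\Sigma_b(K)$. Lemma~\ref{l:lift}(ii), with $U=\R^n\setminus Z(g)$, would give $f\in\Sigma_a(K)$ with $Z(f)\cap Z(g)=\emptyset$.

It follows that $Z(\varphi)$ meets $Z(\psi)$ for every $\psi\in\Sigma_b(F)$. Otherwise, Lemma~\ref{l:lift}(i), applied to $\psi$ with $U=\R^n\setminus Z(\varphi)$, would give $g\in\Sigma_b(K)$ with $Z(g)\cap Z(\varphi)=\emptyset$. Thus $F$ has property $(\mathrm P_{m-b,b})$, and it is a simplex by the induction hypothesis.

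Finally, a $b$-dimensional face of $F$ is the zero set of a sum of $m-b$ barycentric coordinates. Such a sum belongs to $\Sigma_{m-b}(F)$, so the face is a $b$-transversal of $K$.

\medskip\noindent\emph{Step 2. The body $K$ has a facet.}

Take a non-zero $f\in\Sigma_a(K)$. The set $Z(f)$ is a $b$-transversal. Either it has dimension $b$, or Step~1 applies to it. In both cases, $K$ has a $b$-dimensional $b$-transversal. Lemma~\ref{l:facet}(ii) provides $g\in\Sigma_b(K)$ such that $Z(g)$ is $a$-dimensional and has a facet. By $(\mathrm P_{a,b})$, the set $Z(g)$ is an $a$-transversal. We now apply Lemma~\ref{l:facet}(i) to it, with $a$ and $b$ interchanged.

\medskip\noindent\emph{Step 3. Conclusion.}

Let $F=Z(f_0)$ be a facet of $K$. The functions in $C(K)$ that vanish on $F$ are the non-negative multiples of $f_0$, so $f_0\in\Sigma_1(K)$. The facet $F$ is a simplex whose $b$-dimensional faces are $b$-transversals. For $n\ge3$ this is Step~1, as $n-1>b$. For $n=2$ it follows from $f_0\in\Sigma_1(K)=\Sigma_a(K)$.

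We claim that each $g\in\Sigma_1(K)$ is positive at no more than one vertex of $F$. Suppose that $g$ is positive at two vertices $q_0,q_1$. Choose further vertices $q_2,\dots,q_b$, and let $G$ be the face spanned by $q_0,\dots,q_b$. Fix $o\in\inte K$, normalize $g(o)=1$, and put
$$R=\{h\in C(K):h(o)=1\},\qquad\Lambda h=(h(o),h(q_2),\dots,h(q_b)),\qquad g_\eta=(1-\eta)g+\eta .$$
Then $g$ is an extreme point of $R$. By \eqref{e:dubins}, the extreme points of $R(g_\eta)$ lie in $\Sigma_b(K)$. The function $g_\eta$ is a convex combination of at most $n+2$ of them. For small $\eta>0$, Lemma~\ref{l:stable} shows that one of these, say $h$, is so close to $g$ that it is positive at $q_0$ and $q_1$. Also, $h(q_i)=g_\eta(q_i)>0$ for $2\le i\le b$. Hence $Z(h)\cap G=\emptyset$, although $G$ is a $b$-transversal. This proves the claim.

Thus, every $g\in\Sigma_1(K)$ vanishes on one of the $n$ facets of $F$. The functions in $C(K)$ that vanish on a given facet of $F$ form a pointed cone of dimension at most two. This cone has at most two extreme rays, and one of them is spanned by $f_0$. Consequently, $C(K)$ has at most $n+1$ extreme rays. So $K$ is an intersection of at most $n+1$ half-spaces, and is therefore a simplex.
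\end{proof}

\begin{remark}
The condition $a+b=n$ cannot be relaxed to $a+b=n-1$. Let $K$ be the five-dimensional body of real positive semi-definite $3\times3$ matrices of trace one. Then $C(K)$ is the cone of positive semi-definite matrices, and $\Sigma_2(K)$ consists of those of rank at most one. A sum of two such matrices is singular, so $K$ has property $(\mathrm P_{2,2})$.
\end{remark}

We can now prove the main result.

\begin{theorem}[Godbersen's Conjecture in Every Order]\label{t:main}
Let $K\in\conbod$, $p\ge1$, and $\bk=(k_0,\dots,k_p)$ with $|\bk|=n$. Then
$$V\big(-\Delta_pK[n-k_0],\iota_1K[n-k_1],\dots,\iota_pK[n-k_p]\big)\le\frac{(n!)^{p+1}}{(np)!\,k_0!\cdots k_p!}\vol_n(K)^p .$$
If at least two entries of $\bk$ are non-zero, then equality holds if, and only if, $K$ is a simplex.
\end{theorem}
\begin{proof}
The inequality, and equality for simplices, are contained in Theorem~\ref{t:ineq}. Suppose that equality holds, so that $w_{\bk}(K)=1$. By Proposition~\ref{p:helly},
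$$\min_K(f_0+\dots+f_p)=0\qquad\text{whenever }f_j\in\Sigma_{k_j}(K).$$
By continuity, the same is true whenever $f_j\in\overline{\Sigma_{k_j}(K)}$.

Choose an index $j_0$ with $0<k_{j_0}<n$, and set $a=k_{j_0}$ and $b=n-a$. By repeated use of Lemma~\ref{l:merge}, each $g\in\Sigma_b(K)$ is a sum of functions $f_j\in\overline{\Sigma_{k_j}(K)}$ over $j\ne j_0$. Hence $\min_K(f+g)=0$ for all $f\in\Sigma_a(K)$ and $g\in\Sigma_b(K)$. This is property $(\mathrm P_{a,b})$, and Theorem~\ref{t:simplex} shows that $K$ is a simplex.
\end{proof}

\noindent The case $p=1$ is the conjecture in its original form.

\begin{corollary}[Godbersen's Conjecture]
For $K\in\conbod$ and $0<k<n$, one has $V(K[k],-K[n-k])=\binom nk\vol_n(K)$ if, and only if, $K$ is a simplex.
\end{corollary}

\section{Applications to Difference Bodies and Stability}\label{s:app}
Throughout this section, $n\ge2$ and $p\geq1$. Grouping the terms of Theorem~\ref{t:main} gives the coarser form of the higher-order conjecture, which concerns the mixed volumes of $-\Delta_pK$ and $K^p$; see \cite{Kot,FK}.

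\begin{corollary}
For $K\in\conbod$ and $0\le k\le n$,
$$V(-\Delta_pK[k],K^p[np-k])\le\binom nk\vol_n(K)^p .$$
If $0<k<n$, or if $k=n$ and $p\ge2$, then equality holds if, and only if, $K$ is a simplex.
\end{corollary}
\begin{proof}
Expand $K^p=\iota_1K+\dots+\iota_pK$ and use \eqref{e:Vw}. The left-hand side equals
$$\binom nk\vol_n(K)^p\binom{np}{k}^{-1}\sum_{k_1+\dots+k_p=k}w_{(n-k,k_1,\dots,k_p)}(K)\prod_{j=1}^p\binom{n}{k_j}.$$
The products of binomial coefficients sum to $\binom{np}{k}$. In the stated range, some index in the sum has two non-zero entries, and Theorem~\ref{t:main} applies.
\end{proof}

In the same way, \eqref{e:top} gives the sharp bound for unbalanced difference bodies of any order.

\begin{corollary}
For $K\in\conbod$ and $t_0,\dots,t_p>0$,
$$\vol_{np}\Big(\Big\{x:t_0K\cap\bigcap_{j=1}^p(t_jK+x_j)\neq\emptyset\Big\}\Big)\le\vol_n(K)^p\sum_{|\bk|=n}\prod_{j=0}^p\binom{n}{k_j}t_j^{\,n-k_j},$$
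with equality if, and only if, $K$ is a simplex.
\end{corollary}

Finally, knowing the extremizers among all convex bodies yields stability. This does not follow from the polytopal case, even when $K$ is a polytope, since a limit of polytopes need not be one.

\begin{corollary}
Let $|\bk|=n$, and suppose that two entries of $\bk$ are non-zero. For every $\varepsilon>0$, there is $\delta>0$ with the following property. If $K\in\conbod$ and $V_{\bk}(K)$ is at least $1-\delta$ times the right-hand side of \eqref{e:main}, then there are a simplex $T$ and a point $x$ such that
$$T\subset K\subset x+(1+\varepsilon)T .$$
\end{corollary}
\begin{proof}
The ratio $w_{\bk}(K)$ of the two sides of \eqref{e:main} is affine invariant and continuous on $\conbod$. If the claim fails, there are bodies $K^{(\nu)}$ violating the conclusion with $w_{\bk}(K^{(\nu)})\to1$. By the theorems of John and Blaschke, we may assume that they converge to some $K\in\conbod$. Then $w_{\bk}(K)=1$, so $K$ is a simplex by Theorem~\ref{t:main}. For large $\nu$, the conclusion holds for $K^{(\nu)}$ with $T$ a slightly smaller homothetic copy of $K$, a contradiction.
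\end{proof}

\end{document}
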